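# First-order inadmissibility of the maximum likelihood estimator and the exact efficiency bound under interval censoring case 1

Claude

*Autonomous unpublished manuscript*

**Abstract:** We study the estimation of an arbitrary distribution function from current status data. The nonparametric maximum likelihood estimator (NPMLE) is known to have the optimal rate. We prove that it is nevertheless inadmissible to first order. Splitting each of its atoms in two reduces its quadratic risk by a fixed proportion, up to a term $O(1/n)$, simultaneously for all distribution functions and all continuous laws of the examination time. An analogous result holds for Gaussian isotonic regression. We then determine the exact local asymptotic minimax risk at every distribution function and build one estimator that attains it everywhere. The NPMLE misses this bound wherever the bound is positive. The efficient estimator can also be made adaptive to unknown smoothness.

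## Contents

1. Introduction
2. Definition of the estimators
3. Study of the split estimator
4. Study of the window estimator
5. Proofs

## 1. Introduction

A lifetime $X$ with unknown cumulative distribution function (cdf) $F$ is interval censored, case 1, when one records only an examination time $U$, independent of $X$, and the indicator $\delta=\mathbf 1\{X\le U\}$. Such current status data are common in epidemiology, demography and bioassay. The standard estimator of $F$ is the NPMLE of Ayer et al. (1955), which is the isotonic regression of the indicators on the examination times. It converges at rate $n^{-1/3}$, pointwise (Groeneboom and Wellner, 1992) and in $\mathbb L^2$ (van de Geer, 1993).

For complete and for right-censored data, the NPMLE is asymptotically minimax, constant included (Dvoretzky, Kiefer and Wolfowitz, 1956; Wellner, 1982). For current status data it is efficient for smooth functionals of $F$ (Huang and Wellner, 1995). To our knowledge, whether it is efficient for $F$ itself has remained undecided.

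Earlier comparisons with the NPMLE are of two kinds. Results of the first kind improve on it over a subclass. When $F$ is smooth, faster rates are obtained by Yang (2000), by Groeneboom, Jongbloed and Witte (2010), and adaptively by Brunel and Comte (2009). Smoothing or interpolating an isotonic fit is also studied by Mammen (1991) and Oron and Flournoy (2017). Gao, Han and Zhang (2020) improve on isotonic regression for signals with few constant pieces. Gains at particular functions can be paid for elsewhere: Banerjee, Durot and Sen (2019) show that averaging isotonic estimators over many subsamples is superefficient, with a diverging maximal pointwise risk.

Results of the second kind show that isotonic regression is optimal up to constants or logarithms, even locally (Zhang, 2002; Cator, 2011; Chatterjee, Guntuboyina and Sen, 2015). In Gaussian noise, no estimator beats a convex-constrained least squares estimator everywhere by more than a universal factor (Chatterjee, 2014; Chen, Guntuboyina and Zhang, 2017). Sackrowitz and Strawderman (1974) prove finite-sample inadmissibility for ordered binomial parameters. None of these results says whether a uniform improvement can survive in the leading term of the risk.

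We show that it can, and we determine the best possible local maximal risk. No regularity of $F$ is assumed.

* An explicit cdf, computed from the NPMLE in linear time, has risk at most $(1-c)$ times that of the NPMLE, plus $C/n$. The constants $c>0$ and $C$ are universal. The remainder is negligible at every nondegenerate $F$ (Theorem 3.1 and Corollary 3.1).
* The local asymptotic minimax risk at $F$ is $\kappa I(F)n^{-2/3}$, where $I$ is explicit and $\kappa$ is universal. One estimator attains it at every $F$. The NPMLE attains it at no $F$ with $I(F)>0$ (Theorem 4.1 and Corollary 4.1).

The first result rests on a simple observation. Replace a jump of height $J$ by two jumps of height $J/2$, at distance $w$ on either side. If $F$ is constant between them, the integrated squared error drops by exactly $wJ^2/2$, whatever the value of $F$. The move is harmful when $F$ itself jumps at that place. We prove that the NPMLE cannot locate the jumps of any $F$ precisely enough for this to cancel the gain.

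Section 2 describes the model and the two estimators. Section 3 studies the first one. Section 4 gives the efficiency bound, shows that the second estimator attains it, and combines this estimator with that of Brunel and Comte. The longer proofs are gathered in Section 5.

## 2. Definition of the estimators

### 2.1. Model and assumptions

We observe $n$ independent copies $(U_i,\delta_i)$ of $(U,\delta)$. The cdf $F$ ranges over the set $\mathcal F$ of all cdfs on $\mathbb R$. Our only assumption is the following.

**[A]** The cdf $G$ of $U$ is continuous.

Our estimators do not use $G$. The integrated and empirical risks of an estimator $H$ are
$$R_n(H,F)=\mathbb E\int (H-F)^2\,dG,\qquad R_n^e(H,F)=\mathbb E\,\frac1n\sum_{i=1}^n(H-F)^2(U_i).$$

Let $U_{(1)}<\dots<U_{(n)}$ be the ordered times, $Y_i$ the indicator attached to $U_{(i)}$, and $p_i=F(U_{(i)})$. Given the times, the $Y_i$ are independent Bernoulli variables with mean vector
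$$p\in\mathcal M_n=\{q:0\le q_1\le\dots\le q_n\le1\}.$$
To $q\in\mathcal M_n$ we associate the cdf with mass $q_i-q_{i-1}$ at $U_{(i)}$, where $q_0=0$, and with the remaining mass at $U_{(n)}+1$.

Intervals of indices are sets of integers, $\bar Y_A$ is the average of the $Y_i$ over $A$, and $\|\cdot\|$ is the Euclidean norm. The NPMLE $\hat F$ is associated with the vector $\hat p$ of slopes of the greatest convex minorant of the partial sums of $Y$:
$$\hat p_k=\max_{i\le k}\min_{j\ge k}\bar Y_{[i,j]}.\tag{2.1}$$
For $k<n$ we put $J_k=\hat p_{k+1}-\hat p_k$, and we call $k$ a *knot* if $J_k>0$.

### 2.2. Split estimator

An interval $[i,j]\subset[1,n]$ is *flat* for $q\in\mathcal M_n$ if it is empty or if
$$(j-i+1)(q_j-q_i)^2\le q_i(1-q_j).\tag{2.2}$$
Let $\lambda_k(q)$ be the largest integer $r\le k\wedge(n-k)$ such that $(k-r,k+r]$ is flat. Subintervals of flat intervals are flat, so
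$$|\lambda_k(q)-\lambda_l(q)|\le|k-l|.\tag{2.3}$$

For $0<\varepsilon\le1/4$, set $w_k=\lfloor\varepsilon\lambda_k(\hat p)\rfloor$ and
$$\tilde p_i=\hat p_1+\sum_{k<n}\frac{J_k}2\Big(\mathbf 1\{i>k-w_k\}+\mathbf 1\{i>k+w_k\}\Big).\tag{2.4}$$
The *split estimator* $\tilde F$ is the associated cdf. It divides the atom of $\hat F$ at $U_{(k+1)}$ equally between $U_{(k+1-w_k)}$ and $U_{(k+1+w_k)}$. By (2.3), it is obtained from $\hat p$ in $O(n)$ operations.

### 2.3. Window estimator

Let $\Theta(d,V)=\{0\le\theta_1\le\dots\le\theta_d\le V\}$. Let $\rho(d,V)$ be the minimax risk over this set for the observation $Z\sim\mathcal N(\theta,I_d)$ and the loss $\|\cdot\|^2$. Since $\Theta(d,V)$ is compact, a least favourable prior exists and its posterior mean $\phi_{d,V}(Z)$ is minimax (Wald, 1950). Define
$$\kappa=\sup_{d\ge1,\,V>0}\frac{\rho(d,V)}{(dV^2)^{1/3}},\qquad \Psi(u)=\int_0^u z(1-z)\,dz\quad(0\le u\le 1).\tag{2.5}$$
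Clearly $\kappa>0$. Its finiteness is checked in Section 5.5.

Put
$$L=\lceil\log n\rceil,\quad N=\lceil n^{2/3}L^{-12}\rceil,\quad d=L^{20},\quad M=dN,\quad \mu=L/\sqrt N.$$
Consider the windows $W_s=(s,s+M]\cap[1,n]$ for $-M<s<n$. A window is *inner* if $N\le s\le n-M-N$. For an inner window, set
$$a=\bar Y_{(s-N,s]}-\mu,\qquad b=\bar Y_{(s+M,s+M+N]}+\mu.$$
The window is *mild* if it is inner, $1/L\le a<b\le1-1/L$, and $b-a\le L^5/\sqrt N$.

Cut a mild window into consecutive bins $B_1,\dots,B_d$ of $N$ indices, and let
$$\sigma^2=\frac{\Psi(b)-\Psi(a)}{b-a},\qquad V=\Big\lceil\frac{\sqrt N(b-a)}\sigma\Big\rceil,\qquad Z_j=\frac{\sqrt N(\bar Y_{B_j}-a)}{\sigma}.$$
Estimate $p$ on $B_j$ by $a+\sigma\phi_{d,V}(Z)_j/\sqrt N$. On any other window, use the isotonic regression of the data in that window.

Each index receives $M$ estimates. We average them, as in the cycle spinning of Coifman and Donoho (1995), and project the result on $\mathcal M_n$. This gives a vector $p^*$. The *window estimator* $F^*$ is the associated cdf.

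## 3. Study of the split estimator

### 3.1. A pathwise inequality

Write $\Delta_x=p_{x+1}-p_x$ and $T_x=\sum_kJ_k(w_k-|x-k|)_+$ for $1\le x<n$.

**Proposition 3.1.** *For every sample,*
$$\|\hat p-p\|^2-\|\tilde p-p\|^2\ \ge\ \frac12\sum_kw_kJ_k^2-\sum_x\Delta_xT_x.\tag{3.1}$$

*Proof.* Let $q^\pm_i=\hat p_1+\sum_kJ_k\mathbf 1\{i>k\pm w_k\}$, so that $\tilde p=(q^++q^-)/2$. By (2.3), the maps $k\mapsto k\pm w_k$ are nondecreasing. Hence
$$\|q^\pm\|^2=n\hat p_1^2+\sum_k(\hat p_{k+1}^2-\hat p_k^2)(n-k\mp w_k),$$
and the average of these two quantities is $\|\hat p\|^2$. Moreover $q^--q^+=\sum_kJ_k\mathbf 1_{(k-w_k,k+w_k]}$ is a sum of nonnegative vectors. The parallelogram identity gives
$$\|\hat p\|^2-\|\tilde p\|^2=\tfrac14\|q^--q^+\|^2\ge\tfrac12\sum_kw_kJ_k^2.$$
Finally,
$$2\langle\hat p-\tilde p,p\rangle=\sum_kJ_k\sum_{i=1}^{w_k}(p_{k+i}-p_{k+1-i})=\sum_x\Delta_xT_x.\qquad\square$$

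### 3.2. Uniform domination of the NPMLE

Up to additive constants, we shall see that the first sum in (3.1) has expectation at least of order $\varepsilon\,\mathbb E\|\hat p-p\|^2$, while the second has expectation at most of order $\varepsilon^{6/5}\,\mathbb E\|\hat p-p\|^2$. This leads to our main result.

**Theorem 3.1.** *There are universal constants $c_0,\varepsilon_0>0$ such that the following holds for every $\varepsilon\in(0,\varepsilon_0]$, with $C_\varepsilon$ depending only on $\varepsilon$.*

*(i) For all $n$ and all independent Bernoulli variables with mean vector $p\in\mathcal M_n$,*
$$\mathbb E\|\tilde p-p\|^2\le(1-c_0\varepsilon)\,\mathbb E\|\hat p-p\|^2+C_\varepsilon.$$

*(ii) For all $n$, all $F\in\mathcal F$ and all $G$ satisfying* [A],
$$R_n(\tilde F,F)\le(1-c_0\varepsilon)\,R_n(\hat F,F)+\frac{C_\varepsilon}n.\tag{3.2}$$

The remainder is negligible as soon as $\delta$ is not a deterministic function of $U$.

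**Corollary 3.1.** *If $\int F(1-F)\,dG>0$, then $nR_n(\hat F,F)\to\infty$. Consequently,*
$$\limsup_{n\to\infty}\frac{R_n(\tilde F,F)}{R_n(\hat F,F)}\le1-c_0\varepsilon.$$

**Remark 3.1.** Inequality (3.2) covers discrete and singular cdfs. It also covers cdfs that depend on $n$, such as staircases with steps of order $n^{-1/3}$. The gain is therefore not a superefficiency effect.

The phenomenon is not specific to binary data.

**Theorem 3.2.** *Let $Y\sim\mathcal N(p,I_n)$ with real means $p_1\le\dots\le p_n$. Define $\hat p$ by (2.1) and $\tilde p$ by (2.4), with the right-hand side of (2.2) replaced by $1$. There are universal $c_0,\varepsilon_0>0$ such that, for $0<\varepsilon\le\varepsilon_0$,*
$$\mathbb E\|\tilde p-p\|^2\le(1-c_0\varepsilon)\,\mathbb E\|\hat p-p\|^2+C_\varepsilon(1+p_n-p_1).$$

For fixed $V>0$, the maximal risk of $\hat p$ over $\{p_n-p_1\le V\}$ is of order $n^{1/3}$. Isotonic least squares is thus not asymptotically minimax over this class.

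## 4. Study of the window estimator

### 4.1. The efficiency bound

For $F\in\mathcal F$, let $\nu_F$ be the measure with distribution function $\Psi\circ F$. Its total mass is $1/6$. Let $\nu_F'$ be the density of its absolutely continuous part with respect to $G$, and set
$$I(F)=\int(\nu_F')^{2/3}\,dG.$$
When $F$ and $G$ have densities $f$ and $g$, this equals $\int\{fF(1-F)\}^{2/3}g^{1/3}\,dx$. Write $\mathcal B(F_0,\beta)=\{F\in\mathcal F:\sup|F-F_0|\le\beta\}$.

**Theorem 4.1.** *Assume* [A]. *Then $\kappa<\infty$, and for every $F_0\in\mathcal F$ and $\beta>0$,*
$$\liminf_{n\to\infty}\ \inf_H\sup_{F\in\mathcal B(F_0,\beta)}n^{2/3}R_n(H,F)\ge\kappa I(F_0).\tag{4.1}$$
*The infimum is over all estimators, which may depend on $F_0$ and $G$. The window estimator satisfies, for every $F_0\in\mathcal F$,*
$$\lim_{\beta\to0}\ \limsup_{n\to\infty}\sup_{F\in\mathcal B(F_0,\beta)}n^{2/3}R_n(F^*,F)=\kappa I(F_0).\tag{4.2}$$
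*Moreover,*
$$\inf_H\sup_{F\in\mathcal F}R_n(H,F)\ \sim\ \sup_{F\in\mathcal F}R_n(F^*,F)\ \sim\ \kappa\,(6n)^{-2/3}.\tag{4.3}$$

This is a cube-root counterpart of the local asymptotic minimax theorem of Hájek (1972). Exact constants under integrated loss go back to Pinsker (1980) for ellipsoids. As in Donoho and Johnstone (1998) for Besov bodies, our constant is the value of a Gaussian minimax problem.

Applying (4.1) and (4.3) to $H=\tilde F$ and using (3.2) settles the question of the Introduction.

**Corollary 4.1.** *For every $F_0\in\mathcal F$ and $\beta>0$,*
$$\liminf_{n\to\infty}\sup_{F\in\mathcal B(F_0,\beta)}n^{2/3}R_n(\hat F,F)\ge\frac{\kappa I(F_0)}{1-c_0\varepsilon_0}.$$
*The NPMLE is not locally asymptotically minimax at any $F_0$ with $I(F_0)>0$, and it is not asymptotically minimax over $\mathcal F$.*

### 4.2. Adaptation to smoothness

Let $H$ be any estimator with values in $\mathcal F$, and put $n'=n-\lceil n/L\rceil$. Compute $F^*$ and $H$ from the first $n'$ observations. Let $F^\sharp$ be the one with the smaller value of $\sum_{i>n'}(\delta_i-\cdot\,(U_i))^2$.

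**Proposition 4.1.** *For all $F\in\mathcal F$,*
$$R_n(F^\sharp,F)\le(1+1/L)\min\{R_{n'}(F^*,F),R_{n'}(H,F)\}+24L^2/n.$$
*In particular, $F^\sharp$ satisfies (4.2) and (4.3).*

*Proof.* This is the usual hold-out argument. Condition on the first $n'$ observations, and let $r_1\le r_2$ be the losses of the two candidates. The difference of their squared residuals at a new observation has mean $r_2-r_1$ and second moment at most $8(r_1+r_2)$. If $r_2\le(1+1/L)r_1$, there is nothing to prove. Otherwise Chebyshev's inequality bounds the expected excess loss by
$$\frac{8(r_1+r_2)}{(n-n')(r_2-r_1)}\le\frac{24L^2}n.\qquad\square$$

Suppose that $G$ lives on $[0,1]$, with a density bounded above and away from zero. Brunel and Comte (2009, Proposition 4.1) show that their penalized regression estimator, built on dyadic piecewise polynomials of degree larger than $\alpha$, has empirical risk $O(n^{-2\alpha/(2\alpha+1)})$ on balls of the Besov space $\mathcal B_{\alpha,2,\infty}$.

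Take for $H$ the cdf obtained by projecting its fitted values on $\mathcal M_n$. Projection does not increase the empirical risk, and Lemma 5.1 below transfers the bound to $R_n$. Then $F^\sharp$ is a proper cdf that attains these rates without knowing $\alpha$, and it is efficient at every cdf.

**Concluding remarks.** Smoothness is needed to beat the rate of the NPMLE, but not to beat the leading term of its risk. Our proof gives only small values of $c_0$ and $\varepsilon_0$, and we have no closed form for $\kappa$. The tuning of the window estimator is chosen for the proof, not for moderate samples. The numerical efficiency of the NPMLE remains to be determined.

## 5. Proofs

The letters $c$ and $C$ denote positive universal constants that may change from line to line. We decrease $\varepsilon_0$ finitely many times. Statements about vectors refer to independent Bernoulli variables with a fixed mean vector $p\in\mathcal M_n$. We write
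$$v_k=p_k(1-p_k),\qquad\lambda_k=\lambda_k(p),\qquad\hat\lambda_k=\lambda_k(\hat p),\qquad Q=\sum_{k=1}^n\frac{v_k}{\lambda_k+1}.$$

### 5.1. Preliminary lemmas

**Lemma 5.1.** *For every $\eta\in(0,1)$ there is $C_\eta$ such that, for all $F\in\mathcal F$ and all estimators $H$ with values in $\mathcal F$,*
$$|R_n^e(H,F)-R_n(H,F)|\le\eta R_n(H,F)+C_\eta/n.$$

*Proof.* We have
$$(H-F)^2=2\int_0^1|F-a|\,\big(\mathbf 1\{F\le a<H\}+\mathbf 1\{H\le a<F\}\big)\,da.$$
Fix $a$. The set $\{F\le a<H\}$ is the intersection of $\{F\le a\}$ with a right half-line, and $\{H\le a<F\}$ is the intersection of $\{F>a\}$ with a left half-line. Each thus ranges over a deterministic nested family. For $A$ in one of these families, let $S(A)=\sum_i|F(U_i)-a|\mathbf 1_A(U_i)$ and $m(A)=\mathbb ES(A)$. It suffices to show that
$$\mathbb E\sup_A\big(|S(A)-m(A)|-\eta m(A)\big)_+\le C_\eta.$$

For $j\ge0$, let $A_j$ be the largest set with $m(A_j)\le(1+\eta/4)^j$, stopping when the family is exhausted. By [A], equality holds except possibly for the last set. When $m\ge1$ we have $\mathbb E(S-m)^4\le4m^2$, and therefore
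$$\mathbb E\big(|S-m|-\eta m/4\big)_+\le C\eta^{-3}m^{-1}.$$
These bounds are summable along the $A_j$. Every $A$ either lies between two consecutive $A_j$, where we use the monotonicity of $S$ and $m$, or lies in $A_0$, where $|S(A)-m(A)|\le S(A_0)+1$. $\square$

The next lemma is the reverse martingale bound used by Meyer and Woodroofe (2000) and Zhang (2002).

**Lemma 5.2.** *Let $i\le j$, $r=j-i+1$ and $z>0$. Then*
$$\mathbb E(\hat p_i-p_j)_+^2\le\frac{4v_j}r,\qquad\mathbb P(\hat p_i-p_j\ge z)\le\exp\Big(-\frac{rz^2}{2v_j+z}\Big).$$
*The same bounds hold for $p_i-\hat p_j$, with $v_i$ in place of $v_j$.*

*Proof.* By (2.1), $\hat p_i\le\max_{l\le i}\bar Y_{[l,j]}$. This is stochastically smaller than $\sup_{m\ge r}S_m/m$, where the $S_m$ are partial sums of independent Bernoulli($p_j$) variables. The sequence $S_m/m$ is a reverse martingale. Doob's inequalities and Bernstein's bound on the exponential moments of $S_r$ give the claim. The other case is symmetric. $\square$

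**Lemma 5.3.** *For every $K\ge1$,*
$$\sum_{k:\,v_k\lambda_k<K}\frac{v_k}{\lambda_k+1}\le C_K.\tag{5.1}$$
*Moreover,*
$$\mathbb E\|\hat p-p\|^2\le C(Q+1),\qquad Q\le C\big(n^{1/3}(p_n-p_1)^{2/3}+\log(en)\big).\tag{5.2}$$

*Proof.* The indices with $v_k>0$ are covered by the intervals $\{k:y/2<p_k\le y\}$ and $\{k:y/2<1-p_k\le y\}$, for $y=2^{-1},2^{-2},\dots$. Let $A$ be one of them, and let $\omega\le y\wedge(p_n-p_1)$ be the oscillation of $p$ on $A$. For $i,j\in A$ we have $y/4\le p_i(1-p_j)\le y$.

Suppose that $k\in A$ and $\lambda_k<r$. Either $(k-r,k+r]\not\subset A$, which happens for at most $2r$ indices, or $p_{k+r}-p_{k+1-r}>\sqrt{y/(8r)}$. Over the intervals contained in $A$, these increments sum to at most $2r\omega$. Hence
$$\#\{k\in A:\lambda_k<r\}\le2r+6r^{3/2}\omega/\sqrt y.\tag{5.3}$$

Group the indices according to $r/2<\lambda_k+1\le r$, with $r$ a power of two. The contribution of $A$ to $Q$ is at most
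$$Cy\sum_{r\le2n}\min\big(n/r,\ 1+\omega\sqrt{r/y}\big)\le Cy\log(en)+Cy^{2/3}n^{1/3}\omega^{2/3}.$$
Summing over $A$ gives the bound on $Q$. In the same way,
$$\sum_{k:\,v_k\lambda_k<K}\frac{\sqrt{v_k}}{(\lambda_k+1)^{3/2}}\le C\sum_y\sqrt y\sum_{r\le10K/y}\big(r^{-1/2}+\sqrt y\big)\le C_K.\tag{5.4}$$
This implies (5.1), because $v_k(\lambda_k+1)\le K+1$ for these indices.

If $\lambda_k\ge1$, the oscillation of $p$ on $(k-\lambda_k,k+\lambda_k]$ is at most $\sqrt{v_k/\lambda_k}$, and so is that of the variances. Lemma 5.2, applied between $k$ and each end of this interval, gives
$$\mathbb E(\hat p_k-p_k)^2\le C\frac{v_k}{\lambda_k+1}+C\frac{\sqrt{v_k}}{(\lambda_k+1)^{3/2}}.$$
If $\lambda_k=0$, the same bound follows by taking $i=j=k$. The first term dominates when $v_k\lambda_k\ge1$, and (5.4) handles the other indices. $\square$

### 5.2. Local behaviour of the NPMLE

Call $x$ *regular* if $v_x\lambda_x\ge\varepsilon^{-2}$. For a regular $x$, write
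$$v=v_x,\quad\lambda=\lambda_x,\quad h=\sqrt{v/\lambda}\le\varepsilon v,\quad r=\lfloor\lambda/4\rfloor,\quad I_x=[x-r,x+r].$$
Note that $\lambda\ge4\varepsilon^{-2}$. On $(x-\lambda,x+\lambda]$ we have $|p_i-p_x|\le h$ and $v/2\le v_i\le2v$. By (2.3),
$$\tfrac34\lambda_x\le\lambda_k\le\tfrac54\lambda_x\quad\text{and}\quad|k-x|\le\lambda_k/3\qquad\text{for }k\in I_x.\tag{5.5}$$

Let $E_t$ be the event that $|\hat p_i-p_x|\le th$ for all $i\in[x-2r,x+2r]$. Apply Lemma 5.2 to the pairs $(x+2r,x+\lambda)$ and $(x+1-\lambda,x-2r)$. Since $\hat p$ is monotone, we get
$$\mathbb P(E_t^c)\le C/t^2\qquad(t\ge1).\tag{5.6}$$

The first lemma says that no index near $x$ attracts the knots.

**Lemma 5.4.** *If $x$ is regular, $k\in I_x$ and $1\le t\le1/(2\varepsilon)$, then $\mathbb P(J_k>0,\,E_t)\le Ct^2/\lambda$.*

*Proof.* The convex minorant touches the partial sums at a knot. On the event considered, we therefore have, for all $m\le r$,
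$$\bar Y_{(k,k+m]}\ge\hat p_{k+1}\ge p_x-th,\qquad\bar Y_{(k-m,k]}\le\hat p_k\le p_x+th.$$
Dropping the middle terms leaves two independent events. We bound their probabilities by optional stopping and positive correlation, a device from the theory of first-passage times (see Denisov, Sakhanenko and Wachtel, 2018).

Let $S_m=\sum_{i=1}^m(Y_{k+i}-p_x+th)$, let $\tau$ be the first $m$ with $S_m<0$, and let $u_m=\mathbb P(\tau>m)$. The increments have means in $[0,2th]$. We also have $2th\le v\le p_x$ and $S_\tau\ge-p_x$. By Harris's (1960) inequality, nondecreasing functions of independent variables are nonnegatively correlated. Combining this with optional stopping gives
$$u_m\,\mathbb E(S_m)_+\le\mathbb E\big[S_m\mathbf 1\{\tau>m\}\big]\le p_x+2th\sum_{i=0}^{m-1}u_i\le2p_x+2th\sum_{i=1}^{m-1}u_i.\tag{5.7}$$

If $mv\ge1$, then $\mathbb E(S_m)_+\ge c_1\sqrt{mv}$ for a universal $c_1\in(0,1]$. Indeed, with $W=S_m-\mathbb ES_m$,
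$$2\mathbb E(S_m)_+\ge\mathbb E|W|\ge(\mathbb EW^2)^{3/2}/(\mathbb EW^4)^{1/2}.$$
If $m\ge1$ and $mv<1$, then $u_m\le u_1=p_{k+1}\le2p_x$.

Take $s=\lfloor c_1^2\lambda/(64t^2)\rfloor$. We may assume $s\ge1$, since otherwise the lemma is trivial. Put $\Gamma=\max_{1\le m\le s}u_m\sqrt{mv}/p_x$. The preceding bounds yield
$$\Gamma\le\frac{2+4\Gamma t\sqrt{s/\lambda}}{c_1}\le\frac2{c_1}+\frac\Gamma2.$$
Thus $u_s\le Cp_x/\sqrt{sv}$. The same argument for the variables $1-Y_{k+1-i}$ bounds the probability of the second event by $C(1-p_x)/\sqrt{sv}$. The product is at most $C/s\le Ct^2/\lambda$. $\square$

**Lemma 5.5.** *If $x$ is regular, then $\mathbb E\sum_{k\in I_x}w_kJ_k^2\ge c\varepsilon v$.*

*Proof.* Put $h_1=h/12$. We first show that, for a universal $c_2>0$,
$$\mathbb P(\hat p_{x+r}-\hat p_{x+1-r}\ge h_1)\ge c_2.\tag{5.8}$$

*Step 1: a random walk bound.* Let $W_m$ be partial sums of independent centered Bernoulli variables with variances in $[v/2,2v]$. Apply Kolmogorov's inequality on the ranges $m-r\le A\lambda$ and $2^jA\lambda<m-r\le2^{j+1}A\lambda$, $j\ge0$. This gives
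$$\mathbb P\big(\exists m\ge r:\ W_m-W_r<-Ah\lambda-h_1(m-r)\big)\le C/A.$$
Fix a universal $A$ making this at most $1/2$. We have $h\lambda=\sqrt{v\lambda}$ and $\operatorname{Var}W_r\ge v\lambda/10\ge\varepsilon^{-2}/10$. For small $\varepsilon_0$, the Berry–Esseen theorem gives $\mathbb P(W_r\ge(A+1)h\lambda)\ge c$. By independence,
$$\mathbb P(W_m+h_1m\ge3h_1\lambda\ \text{ for all }m\ge r)\ge c.\tag{5.9}$$

*Step 2: proof of (5.8).* At least one of the following statements holds:
$$p_i\ge p_x+3h_1\ \text{ for all }i>x+\lambda,\qquad\text{or}\qquad p_i\le p_x-3h_1\ \text{ for all }i\le x-\lambda.$$
If $\lambda=x\wedge(n-x)$, one of them holds vacuously. Otherwise, put
$$a=p_{x-\lambda},\qquad b=p_{x+\lambda+1},\qquad D=b-a.$$
By maximality of $\lambda$, and since $a\le p_x\le b$,
$$(2\lambda+2)D^2>a(1-b),\qquad a(1-b)\le v\le b(1-a)=a(1-b)+D.\tag{5.10}$$
If $D\le h/2$, then $(2\lambda+2)D^2\le3v/4\le v-D$, contradicting (5.10). So $D>6h_1$, which proves the alternative.

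Assume the first statement; the second is treated symmetrically. Couple the $Y_i$, $i>x$, with smaller Bernoulli variables of mean $p_x$ for $i\le x+\lambda$ and of mean $p_x+3h_1$ afterwards. With $W_m$ their centered sums,
$$\sum_{i=x+1}^{x+m}(Y_i-p_x-2h_1)\ge W_m+h_1m-3h_1\lambda.$$
By (5.9), $\min_{m\ge r}\bar Y_{(x,x+m]}\ge p_x+2h_1$ with probability at least $c$.

Likewise, couple the $Y_i$, $i\le x$, with larger Bernoulli($p_x$) variables and apply (5.9) to their complements. This shows that $\max_{m\ge r}\bar Y_{(x-m,x]}\le p_x+h_1$ with probability at least $c$. The two events are independent, and (2.1) gives (5.8).

*Step 3: conclusion.* By (5.6), choose a universal $t\ge1$ with $\mathbb P(E_t^c)\le c_2/4$. By Lemma 5.4 and Markov's inequality, choose a universal $K_0$ with
$$\mathbb P(E_t,\ I_x\text{ contains more than }K_0\text{ knots})\le c_2/4.$$
By (5.8) and the Cauchy–Schwarz inequality, with probability at least $c_2/2$ the event $E_t$ holds and $\sum_{k\in I_x}J_k^2\ge h_1^2/K_0$.

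Let $s=\lfloor\lambda/(16t^2)\rfloor$. On $E_t$, the interval $(k-s,k+s]$ is flat for $\hat p$ for every $k\in I_x$, because
$$2s(2th)^2\le v/2\le(p_x-th)(1-p_x-th).$$
Thus $w_k\ge\lfloor\varepsilon s\rfloor\ge c\varepsilon\lambda$, where we used $\varepsilon\lambda\ge4/\varepsilon_0$. Since $\lambda h_1^2=v/144$, the lemma follows. $\square$

The last lemma shows that the estimated scale is not too large. For $x<n$, put
$$\Xi_x=\hat\lambda_x\,\hat p_{x+1-\hat\lambda_x}\big(1-\hat p_{x+\hat\lambda_x}\big).$$

**Lemma 5.6.** *For every $x<n$, $\mathbb E\,\Xi_x\le C(v_x\lambda_x+1)$. If $x$ is regular, then $\mathbb P(\hat\lambda_x\ge t\lambda_x)\le Ce^{-ct}$ for all $t>0$.*

*Proof.* Write $v=v_x$ and $\lambda=\lambda_x$, whether or not $x$ is regular. We construct an integer $m_0\ge1$ such that
$$vm_0\le C(v\lambda+1),\qquad\mathbb P(\hat\lambda_x\ge m)\le2e^{-cm/m_0}\quad\text{for }m\ge m_0.\tag{5.11}$$
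The second assertion of the lemma follows at once from (5.11).

If $\lambda=x\wedge(n-x)$, take $m_0=\lambda+1$. Otherwise (5.10) holds. Put $u=b(1-a)$ and $m_0=\lceil\max(2\lambda+2,\,4u/D^2)\rceil$. By (5.10),
$$\frac{vu}{D^2}\le(2\lambda+2)v+\frac uD\le(2\lambda+2)v+1+\sqrt{(2\lambda+2)v},$$
which gives the first part of (5.11).

Suppose that $\hat\lambda_x\ge m\ge m_0$. If both $\hat p_{x+1-m}\le a+D/4$ and $\hat p_{x+m}\ge b-D/4$ held, flatness would give $2m(D/2)^2\le u$, which is false. By Lemma 5.2, each of these two inequalities fails with probability at most $\exp(-cmD^2/u)$. Here we use that $m-\lambda\ge m/2$ and that $a(1-a)$, $b(1-b)$ and $D$ are all at most $u$. This proves (5.11).

Suppose now that $p_x\le1/2$. Couple $Y_x,Y_{x-1},\dots$ with an infinite sequence of larger independent Bernoulli($p_x$) variables, with partial sums $S_l$. Put $S^*(m)=m\sup_{l\ge m}S_l/l$. This is nondecreasing in $m$, and (2.1) gives $m\hat p_{x+1-m}\le S^*(m)$. By Doob's inequality, $(\mathbb ES^*(m)^2)^{1/2}\le C(mv+1)$. Splitting according to the dyadic size of $\hat\lambda_x/m_0$ and using Cauchy–Schwarz, we obtain
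$$\mathbb E\,\Xi_x\le C\sum_{j\ge0}(2^jm_0v+1)e^{-c2^j}\le C(v\lambda+1).$$
If $p_x>1/2$, argue in the same way with $1-Y_{x+1},1-Y_{x+2},\dots$ and $1-\hat p_{x+m}$. $\square$

### 5.3. Proof of Theorem 3.1 and Corollary 3.1

We bound the two sums in (3.1).

*The first sum.* For fixed $k$, (5.5) shows that the sum of $1/\lambda_x$ over the regular $x$ with $k\in I_x$ is at most $C$. Divide the inequality of Lemma 5.5 by $\lambda_x$, sum over regular $x$, and use (5.1). This gives
$$\mathbb E\sum_kw_kJ_k^2\ge c\varepsilon Q-C_\varepsilon.\tag{5.12}$$

*The second sum.* If $|x-k|<w_k$, then (2.3) gives $\hat\lambda_k\le2\hat\lambda_x$, so $w_k\le2\varepsilon\hat\lambda_x$. In particular, $k$ and $k+1$ belong to $(x-\hat\lambda_x,x+\hat\lambda_x]$. By flatness, the corresponding $J_k$ sum to at most $\sqrt{\Xi_x/2}/\hat\lambda_x$. Hence
$$T_x\le\varepsilon\sqrt{2\Xi_x}\,\mathbf 1_{\Omega_x},$$
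where $\Omega_x$ is the event that some knot lies within $2\varepsilon\hat\lambda_x$ of $x$.

If $x$ is not regular, Lemma 5.6 gives $\mathbb ET_x\le C$. These indices contribute at most $C\sum_x\Delta_x\le C$.

If $x$ is regular, take $t=\varepsilon^{-1/5}$, so that $2\varepsilon t\lambda\le r$ for small $\varepsilon_0$. Lemma 5.6, (5.6) and Lemma 5.4 give
$$\mathbb P(\Omega_x)\le Ce^{-ct}+\frac C{t^2}+(4\varepsilon t\lambda+1)\frac{Ct^2}\lambda\le C\varepsilon^{2/5}.$$
By Cauchy–Schwarz and (5.5),
$$\mathbb ET_x\le C\varepsilon^{6/5}\sqrt{v_x\lambda_x}\le C\varepsilon^{6/5}\sum_{k\in I_x}\sqrt{v_k/\lambda_k}.$$

Now fix $k$. If $x$ is regular and $k\in I_x$, then $x$ and $x+1$ lie in $(k-\lambda_k,k+\lambda_k]$. The corresponding $\Delta_x$ therefore sum to at most $\sqrt{v_k/\lambda_k}$. Exchanging the sums yields
$$\mathbb E\sum_x\Delta_xT_x\le C\varepsilon^{6/5}Q+C.\tag{5.13}$$

For small $\varepsilon_0$, (3.1), (5.12) and (5.13) give
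$$\mathbb E\|\hat p-p\|^2-\mathbb E\|\tilde p-p\|^2\ge c\varepsilon Q-C_\varepsilon.\tag{5.14}$$
Together with (5.2), this proves (i). Averaging over the times gives (3.2) for $R_n^e$. Lemma 5.1, with $\eta$ a small multiple of $\varepsilon$, then gives (ii) after decreasing $c_0$. $\square$

*Proof of Corollary 3.1.* By (5.14) with $\varepsilon=\varepsilon_0$, Lemma 5.1 and Fatou's lemma, it suffices to show that $Q\to\infty$ almost surely. Choose $\eta>0$ such that $\{\eta\le F\le1-\eta\}$ has positive $G$-measure. Let $x_0=\inf\{F\ge\eta\}$, and let $k_0$ be the first index with $p_{k_0}\ge\eta$. Then $k_0/n\to G(x_0)$ almost surely.

Fix $s>0$. If $G(x_0)<s$, then $\lambda_{k_0}\le k_0\le sn$ eventually. Otherwise, choose $x_1<x_0$ with $G(x_1)=G(x_0)-s/2$. Eventually $p$ increases by at least $\eta-F(x_1)>0$ on every interval $(k_0-m,k_0+m]\subset[1,n]$ with $m\ge sn$, so no such interval is flat. Hence $\lambda_{k_0}=o(n)$.

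For some $\gamma>0$, (2.3) now gives, eventually,
$$Q\ge\sum_{0\le j\le\gamma n}\frac{\eta(1-\eta)}{\lambda_{k_0}+j+1}\longrightarrow\infty.\qquad\square$$

### 5.4. Proof of Theorem 3.2

Set $v_k=1$ and $\Xi_x=\hat\lambda_x$, and replace each coupling by a shift of the means. Proposition 3.1 is unchanged. The other steps are modified as follows.

* Lemma 5.2 holds with the tail bound $e^{-rz^2/2}$.
* In Lemma 5.3, take the single interval $A=[1,n]$. Then (5.3) becomes $\#\{k:\lambda_k<r\}\le2r+3r^{3/2}(p_n-p_1)$. So (5.1) holds with the bound $C_K(1+p_n-p_1)$. The pointwise argument gives $\mathbb E\|\hat p-p\|^2\le CQ$.
* In Lemma 5.4, a standard normal variable $\xi$ satisfies $\mathbb E(\xi-z\mid\xi>z)\le1$ for $z\ge0$. Hence $\mathbb E[-S_\tau\mathbf 1\{\tau\le m\}]\le1$, and (5.7) holds with $1$ in place of $p_x$. Also $\mathbb E(S_m)_+\ge\sqrt{m/(2\pi)}$ for all $m\ge1$. Each of the two probabilities is therefore at most $C/\sqrt s$.
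* In Lemma 5.5, (5.10) is replaced by $(2\lambda+2)D^2>1$, which again gives $D>h/2$. In Step 3, flatness follows from $2s(2th)^2\le1$.
* In Lemma 5.6, take $u=1$. Then $m_0\le8(\lambda+1)$, and both assertions follow from the tail bound in (5.11).

In Section 5.3, the indices that are not regular now contribute at most $C(p_n-p_1)$ to the second sum. Thus (5.14) holds with remainder $C_\varepsilon(1+p_n-p_1)$, and the theorem follows. $\square$

### 5.5. Proof of Theorem 4.1

#### 5.5.1. Lower bound

In this subsection $(d,V)$ is fixed and arbitrary. Let $\pi$ be a least favourable prior on $\Theta(d,V)$, and put $\gamma=\rho(d,V)/(dV^2)^{1/3}$.

Fix $\eta\in(0,\beta]$ and a bounded interval $[x_0,x_\ell)$. Partition it into finitely many cells $A_l=[x_{l-1},x_l)$ on each of which $F_0$ oscillates by at most $\eta$. Put
$$a_l=F_0(x_{l-1}),\quad b_l=F_0(x_l-),\quad g_l=G(A_l),\quad\sigma_l^2=\min_{a_l\le z\le b_l}z(1-z).$$

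*Construction of a prior.* Consider a cell with $g_l\sigma_l(b_l-a_l)>0$, and drop the index $l$. Let
$$k=\Big\lfloor\Big(\frac{ng(b-a)^2}{\sigma^2dV^2}\Big)^{1/3}\Big\rfloor,\qquad m=\frac{ng}{kd},$$
so that $\sigma V/\sqrt m\le(b-a)/k$. Cut the cell into $k$ consecutive blocks, each made of $d$ left-closed, right-open bins of $G$-mass $m/n$. On bin $j$ of block $u$, set
$$F=z_u+\frac{\sigma\theta_{u,j}}{\sqrt m},\qquad z_u=a+\frac{(u-1)(b-a)}k.$$
The vectors $\theta_u$ are drawn from $\pi$, independently over all blocks and cells. Elsewhere set $F=F_0$. Every such $F$ belongs to $\mathcal B(F_0,\beta)$.

*Bayes risk of a block.* By Jensen's inequality on each bin, the loss of any estimator on block $u$ is at least $(\sigma^2/n)\|\bar\theta-\theta_u\|^2$ for some statistic $\bar\theta$. After projection we may assume $\bar\theta\in\Theta(d,V)$.

Given the examination times, the posterior of $\theta_u$ depends only on the totals $S_j\sim\mathrm{Bin}(m_j,\,z_u+\sigma\theta_{u,j}/\sqrt m)$, where $m_j$ counts the times in bin $j$. The law of $(m_1,\dots,m_d)$ does not depend on $u$, and $m_j/m\to1$ in probability.

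Add to each $S_j$ an independent variable $\zeta_j$, uniform on $(-1/2,1/2)$. This loses no information. Consider any sequence along which $m_j/m\to1$ and $z_u\to z\in[a,b]$. By the de Moivre–Laplace local limit theorem and Scheffé's lemma, for each value of $\theta_u$ the law of
$$\Big(\frac{S_j+\zeta_j-m_jz_u}{\sigma\sqrt m}\Big)_{j\le d}$$
converges in total variation to $\mathcal N\big(\theta_u,\,z(1-z)\sigma^{-2}I_d\big)$. The loss is bounded, so the Bayes risks converge. Their limit is at least $\rho(d,V)$, because $z(1-z)\ge\sigma^2$.

Hence each block contributes at least $(\sigma^2/n)(\rho(d,V)-o(1))$, uniformly in $u$.

*Summation.* The left-hand side of (4.1) is therefore at least
$$\gamma\sum_lg_l^{1/3}\big(\sigma_l^2(b_l-a_l)\big)^{2/3}.$$
Since $z\mapsto z(1-z)$ is $1$-Lipschitz,
$$\int_{A_l}\nu_{F_0}'\,dG\le\Psi(b_l)-\Psi(a_l)\le(\sigma_l^2+\eta)(b_l-a_l).$$
By subadditivity of $z^{2/3}$ and Hölder's inequality, the preceding lower bound is at least
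$$\gamma\Big(\int_{[x_0,x_\ell)}(\nu_{F_0}')^{2/3}\,dG-\eta^{2/3}\Big).$$
Letting $\eta\to0$ and $[x_0,x_\ell)\uparrow\mathbb R$ gives $\gamma I(F_0)$. Taking the supremum over $(d,V)$ proves (4.1).

The cdf $F_0=\Psi^{-1}(G/6)$ has $I(F_0)=6^{-2/3}$, which gives the lower bound in (4.3). By (5.2) and Lemma 5.1, $\sup_FR_n(\hat F,F)\le Cn^{-2/3}$. It follows that $\kappa<\infty$.

#### 5.5.2. Upper bound

We return to the notation of Section 2.3, fix $p\in\mathcal M_n$, and take $n$ large. Note that
$$M\sim L^8n^{2/3},\qquad M\sqrt N\sim L^2n,\qquad L^5\sqrt N\sim n^{1/3}/L.$$
By convexity, $\|p^*-p\|^2$ is at most $1/M$ times the sum of the losses on all windows.

Put $p_s^-=p_{(s-N+1)\vee1}$, $p_s^+=p_{(s+M+N)\wedge n}$ and $\omega_s=p_s^+-p_s^-$. Each increment of $p$ enters at most $M+2N$ of the $\omega_s$, so $\sum_s\omega_s\le M+2N$.

For an inner window, Hoeffding's inequality shows that the two averages defining $a$ and $b$ are within $\mu/2$ of their means, except with probability at most $4e^{-L^2/2}$. These exceptional events contribute $o(1)$ in total. Outside them,
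$$p_s^--2\mu\le a<p_i<b\le p_s^++2\mu\qquad(i\in W_s).\tag{5.15}$$
The pair $(a,b)$ is independent of the data in $W_s$. For each inner window we condition on this pair and assume (5.15).

*Windows that are not mild.* Such a window belongs to one of two deterministic sets:

* the set $\mathcal S_1$ of windows that are not inner or have $\omega_s>L^5/(2\sqrt N)$, for which $\#\mathcal S_1\le Cn/L^3$;
* the set $\mathcal S_2$ of windows with $p_s^+\le2/L$ or $p_s^-\ge1-2/L$, for which $\sum_{\mathcal S_2}\omega_s\le CM/L$.

By (5.2), the risk on such a window is at most $C(M^{1/3}\omega_s^{2/3}+L)$. By Hölder's inequality, their total contribution to $\mathbb E\|p^*-p\|^2$ is at most $Cn^{1/3}L^{-2/3}$.

*Mild windows.* By (5.15), $\theta=\mathbb EZ$ belongs to $\Theta(d,V)$. The loss on $W_s$ equals $\sigma^2\|\phi_{d,V}(Z)-\theta\|^2$ plus the squared deviations of the $p_i$ from their bin averages. The latter total at most $N(b-a)\omega_s\le L^5\sqrt N\,\omega_s$. Over all windows they contribute at most $Cn^{1/3}/L$.

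We now replace $Z$ by a Gaussian vector. The $\mathbb L^1$ Berry–Esseen theorem (Esseen, 1958) states that a sum of independent centered variables with total variance one is within Wasserstein-1 distance $C\sum\mathbb E|\cdot|^3$ of the standard normal law. Here $\sigma^2\ge1/(2L)$ and $\operatorname{Var}Z_j=1+O(L^6/\sqrt N)$. So $Z$ can be coupled with $Z'\sim\mathcal N(\theta,I_d)$ in such a way that $\mathbb E\|Z-Z'\|\le CdL^6/\sqrt N$.

The Jacobian of $\phi_{d,V}$ is the posterior covariance matrix, whose norm is at most $dV^2$. Thus $z\mapsto\|\phi_{d,V}(z)-\theta\|^2$ is Lipschitz with constant $2(dV^2)^{3/2}$. Since $V\le2L^6$, this constant is bounded by a power of $L$, and the replacement costs $o(1)$, uniformly. By (2.5) and (5.15),
$$\sigma^2\,\mathbb E\|\phi_{d,V}(Z)-\theta\|^2\le\kappa\sigma^2(dV^2)^{1/3}+o(1)\le\kappa M^{1/3}\big(\Psi(p_s^+)-\Psi(p_s^-)+2\mu\big)^{2/3}+o(1).$$
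The terms $2\mu$ contribute at most $Cn(\mu/M)^{2/3}\le Cn^{1/3}L^{-2/3}$ in total. We have shown that, uniformly in $p$,
$$\mathbb E\|p^*-p\|^2\le\kappa M^{-2/3}\sum_{s\text{ inner}}\big(\Psi(p_s^+)-\Psi(p_s^-)\big)^{2/3}+o(n^{1/3}).\tag{5.16}$$

*Conclusion.* Fix a partition of $\mathbb R$ into left-open, right-closed intervals $A_1,\dots,A_\ell$, the extreme ones being unbounded. Let $n_l$ count the examination times in $A_l$.

At most $n_l$ of the intervals $(s-N,s+M+N]$ have all their times in $A_l$. Their increments of $\Psi(p)$ sum to at most $(M+2N)\nu_F(A_l)$. At most $\ell(M+2N)$ intervals meet more than one cell, and by Hölder's inequality these contribute $O((\ell M)^{1/3})=o(n^{1/3})$ to (5.16). Applying Hölder's inequality in each cell gives
$$\mathbb E\|p^*-p\|^2\le\kappa\sum_ln_l^{1/3}\nu_F(A_l)^{2/3}+o(n^{1/3}).$$
Average over the times, and use Jensen's inequality and Lemma 5.1. Uniformly in $F\in\mathcal F$,
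$$n^{2/3}R_n(F^*,F)\le\kappa\sum_lG(A_l)^{1/3}\nu_F(A_l)^{2/3}+o(1).\tag{5.17}$$
The trivial partition gives the upper bound in (4.3).

For $F\in\mathcal B(F_0,\beta)$ we have $\nu_F(A_l)\le\nu_{F_0}(A_l)+\beta/2$. By (5.17), the left-hand side of (4.2) is at most $\kappa\int\psi^{2/3}dG$, where $\psi=\nu_{F_0}(A_l)/G(A_l)$ on each cell of positive $G$-mass.

Along refining partitions that generate the Borel sets, $\psi$ converges to $\nu_{F_0}'$ $G$-almost everywhere, by the martingale differentiation theorem. Since $\int\psi\,dG\le1/6$, the functions $\psi^{2/3}$ are uniformly integrable. Hence $\int\psi^{2/3}dG\to I(F_0)$. Together with (4.1), this proves (4.2). $\square$
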